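\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{exa}[thm]{\bf Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\sF}{\mathscr F}
\newcommand{\Hf}{H_{\rm f}}
\newcommand{\Pf}{P_{\rm f}}
\newcommand{\Hs}{H_{\rm s}}
\newcommand{\Ps}{P_{\rm s}}
\newcommand{\Frad}{F_{\rm rad}}
\newcommand{\Prad}{P_{\rm rad}}
\newcommand{\Dom}{{\rm Dom}}
\newcommand{\tO}{\widetilde O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}

\title{\sc Radiation reaction in the\\ semi-relativistic Pauli-Fierz model}
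\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A particle of mass $M>0$ and charge $e$, described by the semi-relativistic Pauli-Fierz Hamiltonian
\[
H=\sqrt{(-i\nabla-eA(x))^2+M^2}+\Hf ,
\]
is prepared at rest and accelerated by a homogeneous force $\ep F(\ep t)$. We prove that, on the macroscopic scale, its mean position solves the Lorentz-Dirac equation up to an error $O(\ep^{1.01})$. The equation appears in its Landau-Lifshitz form, with the renormalized energy-momentum relation. Since the radiation reaction is of order $\ep$, it is resolved by this estimate. The radiated energy is given by the Larmor-Li\'enard formula. The charge and the ultraviolet cutoff are fixed, the photons are massless, and there is no infrared cutoff. The result holds for every $e$ if the momentum stays small, and in any given bounded range of momenta if $e$ is small.
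\end{abstract}

\section{Introduction}
\subsection{Semi-relativistic Pauli-Fierz model and radiation reaction}
This paper deals with the motion of a charged particle in the semi-relativistic Pauli-Fierz (SRPF) model. The Hamiltonian is
\[
H=\sqrt{(-i\nabla-eA(x))^2+M^2}+\Hf ,
\]
where $A(x)$ is the quantized radiation field with an ultraviolet cutoff and $\Hf$ is the energy of the massless photons. When a binding potential is added, the model has a ground state. This was proven in \cite{kms} for $M>0$ and by Hidaka, Hiroshima and Sasaki \cite{hhs} for $M=0$. Such a state represents the physical particle, that is, the bare charge together with its photon cloud. Without a potential the total momentum $P$ is conserved, and the physical particle has an energy-momentum relation $E(P)$.

We ask how this particle responds to a weak external force $\ep F(\ep t)$. Classical electrodynamics makes a definite prediction. In the macroscopic variables $s=\ep t$ and $\mathsf q=\ep x$ it reads
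\begin{gather}
\dot{\mathsf q}=\nabla E(\mathsf p),\qquad \dot{\mathsf p}=F+\ep\Frad,\label{LD}\\
\Frad=\frac{e^2}{6\pi}\Big(\gamma^2\ddot u+3\gamma^4(u\cdot\dot u)\dot u+\gamma^4(u\cdot\ddot u)u+3\gamma^6(u\cdot\dot u)^2u\Big),\label{Frad}
\end{gather}
where $u$ is the velocity and $\gamma=(1-u^2)^{-1/2}$. This is the Lorentz-Dirac equation \cite{dirac}. If $u$ in \eqref{Frad} is taken along the solution with $\ep=0$, one obtains its Landau-Lifshitz form, which has no runaway solutions; see \cite{spohn}. To our knowledge, \eqref{LD} has not been proven for a quantum field Hamiltonian at fixed charge and fixed Planck constant. There are three obstacles.
\begin{description}
\item[(no gap)] $E(P)$ is the bottom of the essential spectrum of the fiber Hamiltonian $H(P)$.
\item[(no eigenvector)] A moving charge carries infinitely many soft photons, so the adiabatic evolution has no ground state to follow \cite{bn,hh}.
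\item[(small effect)] The radiation reaction is a correction of order $\ep$ to a motion which lasts for a time of order $\ep^{-1}$.
\end{description}
The purpose of this paper is to derive \eqref{LD} from the dynamics generated by $H-\ep F(\ep t)\cdot x$.

\subsection{Technical ideas and the main result}
We split the photons at an energy $\kappa\gg\ep$. The soft photons, $|k|<\kappa$, are described by the coherent state of a classical field. This field produces $\Frad$. Its quantum fluctuations leave a remainder of order $\kappa^2$ in the Schr\"odinger equation, and we need
\[
\kappa^2\ll\ep^{3/2}.
\]
The particle and the hard photons form a system with a gap of order $\kappa$. If its spectral data vary with $P$ on a scale $\tau$, then the adiabatic expansion requires
\[
\ep\ll\kappa\tau .
\]
Direct perturbation theory gives $\tau=\kappa^{1/2}$, and with this value the two conditions are incompatible. The main technical step is the improvement to $\tau=\kappa^{2/7}$. We obtain it by inserting a second cutoff $\lambda\gg\kappa$ and removing the dependence of the harder system on a complex momentum by a similarity transformation (Lemma \ref{step}). Both conditions then hold for $\kappa\approx\ep^{10/13}$.

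In this way we construct an approximate solution whose error in norm is about $\ep^{7/13}$. That is much larger than the effect to be computed. However, the term linear in this error contributes to the velocity essentially as a time derivative, so that only the square of the error matters for the position. The outcome is Theorem \ref{main}.

\subsection{Previous results and organization}
For a classical extended charge the radiation reaction was derived by Kunze and Spohn \cite{ks}. The limit $\hbar\to0$ of the Pauli-Fierz dynamics leads to that classical model \cite{afh,jl}. In the physics literature the self-force has been obtained from quantum electrodynamics by formal or perturbative computations, for instance in \cite{ms,hm}.

At fixed $\hbar$, the semiclassical motion of a dressed particle was established in \cite{ts} in the presence of a gap. Without an infrared cutoff, an effective Hamiltonian dynamics in a slowly varying potential was obtained in \cite{bcffs} at small coupling. Tenuta and Teufel \cite{tt} and Tenuta \cite{te} treated the limit of slow particles. They found an effective Hamiltonian and the leading term of the emitted radiation, with a Larmor formula. The effective equations of motion in these works are conservative.

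Our spectral analysis removes the infrared cutoff shell by shell with a coherent dressing. This idea is due to Pizzo \cite{pizzo}; see also \cite{cfp}. K\"onenberg and Matte \cite{km} used it to prove that the mass shell of the SRPF model with spin is $C^2$ and strictly convex at small coupling. To start the iteration at arbitrary coupling, we use the positivity method of \cite{hir07,hir14} and the compactness argument of \cite{hhs}, which develops that of \cite{gll}. Compactness at zero total momentum was used for the non-relativistic model in \cite{hs}. The higher-order adiabatic expansion is standard \cite{nenciu}.

Section \ref{s2} contains the definitions and the main theorem. In Section \ref{s3} we expand the kinetic energy. In Section \ref{s4} we prove a gap estimate at zero momentum, and in Section \ref{s5} we study the dependence on the momentum. In Section \ref{s6} we solve the soft and the hard problem separately. The two are combined in Section \ref{s7}.

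\section{Definition of the model and main results}\label{s2}
\subsection{Definition of the model}
We use Heaviside-Lorentz units with $\hbar=c=1$. The one-photon space is
\[
\mathfrak h=\{f\in L^2(\RR^3;\CC^3)\mid k\cdot f(k)=0\},
\]
and $\sF$ is the boson Fock space over $\mathfrak h$, with vacuum $\Omega$. We write $\omega=|k|$, $\hat k=k/|k|$, $\Hf=d\Gamma(\omega)$, $\Pf=d\Gamma(k)$ and $N=d\Gamma(1)$. The annihilation operator $a(f)$ is antilinear in $f$ and has kernel $a(k)$. We put $\phi(f)=a^\dagger(f)+a(f)$.
\begin{enumerate}
\item[\bf(A1)] $M>0$, and $\hat\varphi\in C_0^\infty(\RR^3)$ is real, radial and equal to $1$ near $k=0$.
\end{enumerate}
This is assumed throughout. Define $G_\mu\in\mathfrak h$ and the radiation field by
\[
G_\mu(k)_\nu=\frac{\hat\varphi(k)}{\sqrt{16\pi^3\omega}}(\delta_{\mu\nu}-\hat k_\mu\hat k_\nu),\qquad
A_\mu=\phi(G_\mu),\qquad A(x)=e^{-ix\cdot\Pf}Ae^{ix\cdot\Pf}.
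\]
For a triple $D=(D_1,D_2,D_3)$ of self-adjoint operators, $D^2$ is the form sum of the $D_\mu^2$ and $T(D)=\sqrt{D^2+M^2}$. For $e\in\RR$ and $P\in\RR^3$ we set
\[
D(P)=P-\Pf-eA,\qquad H(P)=T(D(P))+\Hf,\qquad E(P)=\inf\sigma(H(P)).
\]
Each $D_\mu(P)$ is essentially self-adjoint on $\Dom(\Hf)$ by Nelson's commutator theorem. Its commutator with $(1+\delta\Hf)^{-1}$ tends to zero in norm as $\delta\downarrow0$, so $\Dom(\Hf)$ is a form core for $D(P)^2$. Since $T(D(P))\le C(\Hf+1)$, the form sum $H(P)$ has form domain $\Dom(\Hf^{1/2})$.

The unitary $e^{ix\cdot\Pf}$ followed by the Fourier transformation identifies $L^2(\RR^3)\otimes\sF$ with $L^2(\RR^3_\xi;\sF)$. In this representation
\[
H=\int^\oplus H(\xi)\,d\xi,\qquad x=i\nabla_\xi .
\]

\subsection{The main results}
We first record the static facts needed to state the theorem.
\begin{prop}\label{static}
For every $e\in\RR$ the operator $H(0)$ has a normalized ground state $\Psi_{\rm g}$, unique up to a phase. There is $P_*(e)>0$, with $P_*(e)\to\infty$ as $e\to0$, such that on the ball $|P|\le2P_*(e)$ the function $E$ is $C^2$, its Hessian is Lipschitz continuous, and $|\nabla E|<1$.
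\end{prop}
The force and the initial state are as follows.
\begin{enumerate}
\item[\bf(A2)] $F\in C^\infty([0,s_*];\RR^3)$ vanishes near $0$, and $P(s)=\int_0^sF$ satisfies $|P(s)|\le P_*(e)$.
\item[\bf(A3)] The initial state is $\xi\mapsto f_\ep(\xi)\Psi_{\rm g}$, where $f_\ep(\xi)=\ep^{-6/5}f(\ep^{-4/5}\xi)$ and $f\in C_0^\infty(\{|\xi|<1\})$ is real, even and normalized in $L^2$.
\end{enumerate}
Thus the dressed particle is initially at rest at the origin. Its width $\ep^{-4/5}$ is negligible on the macroscopic scale $\ep^{-1}$.

The solution of the Schr\"odinger equation with Hamiltonian $H-\ep F(\ep t)\cdot x$ is, at time $t=s/\ep$, the vector $e^{iP(s)\cdot x}f_\ep\psi(s,\cdot)$, where
\begin{equation}\label{SE}
i\ep\partial_s\psi(s,\xi)=H(\xi+P(s))\psi(s,\xi),\qquad\psi(0,\xi)=\Psi_{\rm g}.
\end{equation}
Equation \eqref{SE} is well posed because $H(P)-H(0)$ is bounded and smooth in $P$ (Lemma \ref{shift}). We denote expectations in this solution by $\langle\,\cdot\,\rangle_s$.

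Let $u(s)=\nabla E(P(s))$, define $\Frad$ by \eqref{Frad}, and let $(\mathsf q_\ep,\mathsf p_\ep)$ solve \eqref{LD} with zero initial data. The Larmor-Li\'enard power and the radiated momentum are
\[
\mathcal W=\frac{e^2}{6\pi}\big(\gamma^4\dot u^2+\gamma^6(u\cdot\dot u)^2\big),\qquad\Prad(s)=\int_0^s\mathcal Wu\,ds' .
\]
\begin{thm}\label{main}
Assume (A1)--(A3). There is a constant $C$ such that, for all small $\ep>0$ and all $s\in[0,s_*]$,
\begin{gather}
\big|\ep\langle x\rangle_s-\mathsf q_\ep(s)\big|\le C\ep^{1.01},\label{main1}\\
\Big|\langle H\rangle_s-E\big(P(s)-\ep\Prad(s)\big)-\ep\int_0^s\mathcal W\,ds'\Big|\le C\ep^{1.01}.\label{main2}
\end{gather}
\end{thm}
\begin{rem}
The interaction changes $\sqrt{P^2+M^2}$ into $E(P)$ to all orders in $e$. In contrast, the coefficient $e^2/6\pi$ receives no correction and does not depend on $\hat\varphi$.
\end{rem}
\begin{rem}
We do not treat spin, the case $M=0$, or forces which depend on $x$. For small $e$ the Hessian of $E$ is positive (Example \ref{ex}). For large $e$ we neither use nor prove a lower bound on it.
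\end{rem}

\section{Bounds of the kinetic energy}\label{s3}
We write $X\lesssim Y$ or $X=O(Y)$ for bounds which are uniform in the infrared cutoffs and in $\ep$. They are also uniform in the parameters $b$ and $\delta$ used below, and for $e$ and $P$ in bounded sets.

For $\lambda\ge0$ let $\sF_\lambda$ be the Fock space of the photons with $|k|\ge\lambda$. We denote by $D_\lambda(P)$, $H_\lambda(P)$ and $E_\lambda(P)$ the objects defined as above in $\sF_\lambda$. By parity, $E_\lambda$ is even.

\subsection{Shift of the momentum}
Let $m_t=\sqrt{t^2+M^2}$. For $\zeta\in\CC^3$ with $|\zeta|\le M/4$ put
\[
R_t(\zeta)=(D^2+2\zeta\cdot D+\zeta\cdot\zeta+m_t^2)^{-1}.
\]
The Neumann series around $\zeta=0$ converges and gives, with constants depending only on $M$,
\begin{equation}\label{res}
\norm{R_t}\lesssim m_t^{-2},\qquad\norm{D_\mu R_t}+\norm{R_tD_\mu}\lesssim m_t^{-1},\qquad\norm{D_\mu R_tD_\nu}\lesssim1 .
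\end{equation}
We define $T(D+\zeta)$ by the formula
\begin{equation}\label{sqrt}
T(D+\zeta)-T(D)=\frac2\pi\int_0^\infty t^2\big(R_t(0)-R_t(\zeta)\big)dt,
\end{equation}
which is the usual representation of the square root when $\zeta$ is real.
\begin{lem}\label{shift}
The operator \eqref{sqrt} is bounded and analytic in $\zeta$. Its gradient is
\[
v(\zeta)=\frac4\pi\int_0^\infty t^2R_t(\zeta)(D+\zeta)R_t(\zeta)\,dt .
\]
With $v=v(0)$ we have, for all $\eta\in\RR^3$,
\[
\norm{T(D+\eta)-T(D)}\le|\eta|,\qquad\norm{T(D+\eta)-T(D)-\eta\cdot v}\lesssim|\eta|^2 .
\]
\end{lem}
\begin{proof}
By \eqref{res}, $R_t(0)-R_t(\zeta)=2R_t(0)\,\zeta\cdot D\,R_t(0)+O(|\zeta|^2m_t^{-4})$. For real $\eta$ the L\"owner-Heinz inequality gives $\pm\eta\cdot D\le|\eta|(D^2)^{1/2}$. As in \cite[Section 4]{hhs}, we use
\begin{equation}\label{int}
\int_0^\infty t^2R_t(0)^2dt=\frac\pi4T(D)^{-1}
\end{equation}
to conclude that $\norm{\eta\cdot v}\le|\eta|$. The same bounds hold with $D+\eta$ in place of $D$. Integrating along segments completes the proof.
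\end{proof}
In particular $E_\lambda$ is $1$-Lipschitz, and $E_\lambda(P)-C|P|^2$ is concave for some $C=C(M)$. From now on $v$ refers to the hard kinetic momentum $D=D_\lambda(p)$ under consideration.
\begin{lem}\label{sc}
Suppose that, for some $u_0\in\RR^3$ and $b\ge1$,
\begin{equation}\label{semi}
E_\lambda(p+\eta)\ge E_\lambda(p)+\eta\cdot u_0-b|\eta|^2\qquad(\eta\in\RR^3).
\end{equation}
Let $K=H_\lambda(p)-E_\lambda(p)$. Then for all $y>0$,
\[
\norm{(K+y)^{-1/2}(v-u_0)(K+y)^{-1/2}}\lesssim(b/y)^{1/2}.
\]
\end{lem}
\begin{proof}
By Lemma \ref{shift} and \eqref{semi}, $K+\eta\cdot(v-u_0)+(b+C)|\eta|^2\ge0$. Take all $\eta$ with $|\eta|^2=y/b$.
\end{proof}

\subsection{Soft photons}
For $0\le\kappa<\lambda$ we write $\sF_\kappa=\sF_\lambda\otimes\sF_{\rm s}$. The second factor contains the \emph{soft} photons, $\kappa\le|k|<\lambda$, with energy $\Hs$ and momentum $\Ps$. Let $W(\alpha)=e^{a^\dagger(\alpha)-a(\alpha)}$ for a soft one-photon vector $\alpha$. Since $W(\alpha)$ shifts $a(k)$ by $\alpha(k)$,
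\begin{equation}\label{weyl}
W(\alpha)^*H_\kappa(P)W(\alpha)=T(D_\lambda(p)-\Xi)+\Hf+\phi(\omega\alpha)+\ip\alpha{\omega\alpha},
\end{equation}
where, with $G$ restricted to soft momenta,
\begin{equation}\label{Xi}
\begin{gathered}
\Xi=\Ps+\phi(g),\qquad g=eG+k\alpha,\\
p=P-\Pi[\alpha],\qquad\Pi[\alpha]=\ip\alpha{k\alpha}+2e\,{\rm Re}\ip G\alpha .
\end{gathered}
\end{equation}
Put $\norm\psi_{\rm s}=\norm{(\Hs+\lambda)^{1/2}\psi}$, and let $\nu$ satisfy $\norm{\phi(g)\psi}\le\nu\norm\psi_{\rm s}$. We call $g$ \emph{regular} if $\lambda\le1$ and $|g(k)|\lesssim\omega^{-1/2}$. In that case
\[
\norm g\lesssim\lambda,\qquad\norm{\omega^{-1/2}g}\lesssim\lambda^{1/2},\qquad\nu\lesssim\lambda^{1/2},
\]
and $\Xi=O(\lambda)$ on vectors with a bounded number of soft photons.
\begin{lem}\label{soft}
Let $D=D_\lambda(p)$ and $|\zeta|\le M/4$.
\begin{enumerate}
\item[\rm(1)] We have $T(D+\zeta-\Xi)=T(D+\zeta)-v(\zeta)\cdot\Xi+\cR(\zeta)$, where
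\[
|\ip\varphi{\cR(\zeta)\psi}|\lesssim\norm{\Xi\varphi}\norm{\Xi\psi}.
\]
If $g$ is regular and $\psi$ has at most one soft photon, then $\norm{\cR(\zeta)\psi}\lesssim\lambda^2\norm\psi$.
\item[\rm(2)] We have $T(D+\zeta-\Xi)=T(D+\zeta-\Ps)+Y_1+Y_2$. Here $Y_1$ changes $\Hs$ by at most $\lambda$, and with $T'=T(D-\Ps)$,
\begin{gather*}
|\ip\varphi{Y_1\psi}|\lesssim\nu\big(\norm{T'^{1/2}\varphi}\norm\psi_{\rm s}+\norm\varphi_{\rm s}\norm{T'^{1/2}\psi}\big),\\
|\ip\varphi{Y_2\psi}|\lesssim\nu^2\norm\varphi_{\rm s}\norm\psi_{\rm s}.
\end{gather*}
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to consider vectors with finitely many soft photons. In case (1) put $D^0=D+\zeta$, $B=\Xi$ and $\norm\psi_B=\norm{\Xi\psi}$. In case (2) put $D^0=D+\zeta-\Ps$, $B=\phi(g)$ and $\norm\psi_B=\nu\norm\psi_{\rm s}$. Let $\tilde D=D^0-B$, and let $R$ and $\tilde R$ be the resolvents $R_t$ belonging to $D^0$ and $\tilde D$. Then
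\[
\Delta:=\tilde D^2-(D^0)^2=-(\tilde D\cdot B+B\cdot D^0)=-(D^0\cdot B+B\cdot\tilde D),
\]
and
\[
R-\tilde R=-R(D^0\cdot B+B\cdot D^0)R+RB^2R-R\Delta\tilde R\Delta R .
\]
The operators $R$ and $D^0$ commute with $\Xi$ in case (1) and with $\Hs$ in case (2). Hence
\[
\norm{BR\psi}\lesssim m_t^{-2}\norm\psi_B,\qquad\norm{B_\mu D^0_{\mu'}R\psi}\lesssim m_t^{-1}\norm\psi_B,
\]
and likewise for $R^*$. Insert the first expression for $\Delta$ to the right of $\tilde R$, and the second to its left. By \eqref{res} for $\tilde R$, the last two terms of $R-\tilde R$ are bounded as forms by $Cm_t^{-4}\norm\varphi_B\norm\psi_B$. Multiplying by $2t^2/\pi$ and integrating, we obtain the form bounds on $\cR$ and $Y_2$.

In case (1) the integral of the first term is $-v(\zeta)\cdot\Xi$. In case (2) we call it $Y_1$. It is linear in $\phi(g)$, and its other factors commute with $\Hs$, so it changes $\Hs$ by at most $\lambda$. For $\zeta=0$ its bound follows from the Schwarz inequality and \eqref{int}. The terms containing $\zeta$ have an additional factor $m_t^{-1}$ and converge absolutely.

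For the norm bound in (1) we use instead $R-\tilde R=R\Delta R-\tilde R\Delta R\Delta R$ with $\Delta=-2D^0\cdot\Xi+\Xi^2$. On vectors with a bounded number of soft photons we have $\Delta R=O(\lambda m_t^{-1})$. Thus $R\Xi^2R$ and $\tilde R\Delta R\Delta R$ are $O(\lambda^2m_t^{-4})$ on $\psi$.
\end{proof}
Take $\kappa=0$ and $\alpha=0$ in Lemma \ref{soft} (2). This gives
\begin{equation}\label{cont}
\pm\big(H(P)-H_\lambda(P-\Ps)-\Hs\big)\lesssim\lambda^{1/2}(\Hf+1).
\end{equation}
The operator $H_\lambda(P-\Ps)+\Hs$ has lowest energy $E_\lambda(P)$, because $E_\lambda$ is $1$-Lipschitz. Therefore $E_\lambda\to E$ locally uniformly as $\lambda\to0$.

\section{Spectral gap at zero momentum}\label{s4}
We say that an operator \emph{has gap} $y$ if the bottom of its spectrum is a simple eigenvalue and the rest of the spectrum is at distance at least $y$. In this section $e$ is arbitrary, and we prove the following.
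\begin{prop}\label{gap}
For all sufficiently small $\lambda>0$, the operator $H_\lambda(0)$ has gap $\lambda/2$.
\end{prop}
The first lemma follows the method of \cite{hir07,hir14}.
\begin{lem}\label{PF}
For $\lambda\ge0$ we have $E_\lambda(P)\ge E_\lambda(0)$. The operator $H(0)$ has at most one ground state, up to a scalar.
\end{lem}
\begin{proof}
Use the Schr\"odinger representation of the Fock space associated with the conjugation $f(k)\mapsto-\overline{f(-k)}$. This conjugation fixes $iG_\mu$ and commutes with $e^{-t\omega}$ and $e^{itk_\mu}$. Hence $e^{itA_\mu}$, $e^{-t\Hf}$ and $e^{itP_{{\rm f}\mu}}$ preserve positivity, and so does $e^{itD_\mu(0)}=e^{-itP_\mu}e^{itD_\mu(P)}$. A Gaussian average in $t$, the Trotter-Kato formula and subordination now give
\[
|e^{-tT(D(P))}\psi|\le e^{-tT(D(0))}|\psi|,\qquad|e^{-tH(P)}\psi|\le e^{-tH(0)}|\psi| .
\]
The same holds with a cutoff, which proves the first claim.

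If $H(0)$ had two independent ground states, it would have a real one $\psi$ orthogonal to $\Omega=1$. Then $\psi_+$ is also a ground state, and the indicator function $\chi$ of $\{\psi>0\}$ commutes with $e^{-tH(0)}$. So $\chi$ lies in the form domain and $\ip\chi{H(0)(1-\chi)}=0$. The forms of $T(D(0))$ and $\Hf$ are both non-positive on this pair, since their semigroups preserve positivity. Hence $\ip\chi{\Hf\chi}=-\ip\chi{\Hf(1-\chi)}=0$, and $\chi$ is constant. This contradicts $\psi\perp1$.
\end{proof}
\begin{lem}\label{pull}
Let $0<\lambda\le1$ and $E_\lambda(0)\le z\le E_\lambda(0)+\lambda/2$. Let $\psi$ be a unit vector in the spectral subspace of $H_\lambda(0)$ for $[z,z+\lambda^3]$. Then there is a function $w$ on $\{|k|\ge\lambda\}$ such that
\[
\int\norm{a(k)\psi-w(k)}^2dk\lesssim\lambda^3,\qquad\norm{w(k)}\lesssim|\hat\varphi(k)|\,\omega^{-1}.
\]
On compact subsets of $\RR^3\setminus\{0\}$, $w$ is Lipschitz continuous, uniformly in $\lambda$, $z$ and $\psi$.
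\end{lem}
\begin{proof}
Let $D=D_\lambda(0)$. We have $a(k)D=(D-k)a(k)-eG(k)$ and $G(k)\cdot k=0$. Inserting this into the resolvent representation of $T$ gives the pull-through formula
\begin{equation}\label{pt}
\big(H_\lambda(-k)+\omega-z\big)a(k)\psi=a(k)(H_\lambda(0)-z)\psi+eJ(k)\psi ,
\end{equation}
where
\[
J(k)=\frac4\pi\int_0^\infty t^2R_t(-k)\,G(k)\cdot D\,R_t(0)\,dt=G(k)\cdot v+O(\omega|G(k)|).
\]
To justify the computation, replace $a(\cdot)$ by the bounded map $a(\cdot)(1+\delta N)^{-1}$ into $L^2(dk;\sF_\lambda)$. The additional commutator with $D_\mu$ is uniformly bounded and tends to zero strongly as $\delta\downarrow0$. By \eqref{int} and dominated convergence, its contribution vanishes in the dual of the form domain.

Put $B(k)=H_\lambda(-k)+\omega-z$ and $K=H_\lambda(0)-E_\lambda(0)$. Lemma \ref{PF} gives $B(k)\ge\omega/2$, and Lemma \ref{shift} gives $B(k)\ge K-\omega/2$. Hence $K+\omega\lesssim B(k)$. Define $w(k)=eB(k)^{-1}J(k)\psi$. The first bound follows from \eqref{pt} and $\norm{\Hf^{1/2}(H_\lambda(0)-z)\psi}\lesssim\lambda^3$.

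By Lemma \ref{PF}, Lemma \ref{sc} applies with $u_0=0$ and $b=1$. It gives $\norm{(K+\omega)^{-1/2}v\psi}\lesssim1$, so $\norm{B(k)^{-1}v\psi}\lesssim\omega^{-1/2}$. This proves the second bound. Finally, $B(k)^{-1}$ and $J(k)$ are locally Lipschitz in norm away from $k=0$.
\end{proof}
\begin{proof}[Proof of Proposition \ref{gap}]
Let $\lambda_j\to0$, and let $\psi_j\in\sF_{\lambda_j}\subset\sF$ be vectors as in Lemma \ref{pull}. Then $\ip{\psi_j}{N\psi_j}$ is bounded. Given $\delta>0$, let $\mathfrak p$ be the finite-rank projection in $L^2(\RR^3;\CC^3)$ onto the functions which are constant on the cubes of a fine grid in a large compact subset of $\RR^3\setminus\{0\}$, and zero elsewhere. By Lemma \ref{pull} we can choose it so that
\[
\limsup_j\ip{\psi_j}{d\Gamma(1-\mathfrak p)\psi_j}=\limsup_j\norm{(1-\mathfrak p)a(\cdot)\psi_j}^2\le\delta .
\]
Now $1-\Gamma(\mathfrak p)\le d\Gamma(1-\mathfrak p)$, and $\Gamma(\mathfrak p)1(N\le n)$ has finite rank. So $\{\psi_j\}$ is relatively compact. By \eqref{cont} and lower semicontinuity, every limit point is a ground state of $H(0)$.

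Suppose that the proposition fails along a sequence $\lambda_j\to0$. Then the spectral subspace for $[E_{\lambda_j}(0),E_{\lambda_j}(0)+\lambda_j/2]$ has dimension at least two. Dividing this interval into pieces of length at most $\lambda_j^3$, we find two orthogonal vectors as in Lemma \ref{pull}. Their limits are orthonormal ground states of $H(0)$, in contradiction to Lemma \ref{PF}.
\end{proof}

\section{Regularity of the mass shell}\label{s5}
From now on all cutoffs lie in the region where $\hat\varphi=1$. The classical field of a charge with constant velocity $u$, $|u|<1$, is
\begin{equation}\label{alphau}
\alpha_u(k)=\frac{e\,u\cdot G(k)}{\omega-k\cdot u}=\omega^{-3/2}\Theta(\hat k,u),\qquad
\Theta(\hat k,u)=\frac e{\sqrt{16\pi^3}}\,\frac{u-(\hat k\cdot u)\hat k}{1-\hat k\cdot u}.
\end{equation}
By homogeneity, $\Pi[\alpha_u1_{\kappa\le|k|<\lambda}]=(\lambda-\kappa)\varpi(u)$, where $\varpi$ is smooth and $\varpi(0)=0$.

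The operator $H_\kappa(P)$ commutes with complex conjugation in $k$-space. When it has a gap, we choose its normalized ground state $\Psi_\kappa(P)$ real and continuous in $P$. We write $R^\perp_\kappa(P)$ for the reduced resolvent at $E_\kappa(P)$. The symbol $\tO(y)$ denotes a quantity of norm at most $C|\log\kappa|^Cy$. The aim of this section is the following proposition, which contains the rest of Proposition \ref{static}.
\begin{prop}\label{shell}
For every $e$ there are $P_*>0$, $\lambda_0>0$ and $\bar v<1$, with $P_*\to\infty$ as $e\to0$, such that the following hold for $\kappa=\lambda_n:=2^{-n}\lambda_0$ and $|P|\le2P_*$.
\begin{enumerate}
\item[\rm(1)] $H_\kappa(P)$ has gap $c_0\kappa$, where $c_0=(1-\bar v)/2$. Moreover $|\nabla E_\kappa|\le\bar v$, and $\nabla^2E_\kappa$ and $\nabla^3E_\kappa$ are bounded uniformly in $\kappa$.
\item[\rm(2)] $E$ is $C^2$, $\nabla^2E-\nabla^2E_\kappa=\tO(\kappa)$, and
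\[
\nabla E=\nabla E_\kappa-\kappa\,\nabla^2E\,\varpi(\nabla E)+\tO(\kappa^{3/2}).
\]
\item[\rm(3)] $H(0)$ has a ground state $\Psi_{\rm g}$, and $\Psi_{\rm g}-\Psi_\kappa(0)\otimes\Omega=\tO(\kappa)$.
\item[\rm(4)] Let $\tau=\kappa^{2/7}$. For every multi-index $\beta$, the quantities $\partial^\beta\nabla^2E_\kappa$, $\partial^\beta\nabla\Psi_\kappa$ and $\kappa\,\partial^\beta R_\kappa^\perp$ are $\tO(\tau^{-|\beta|})$.
\end{enumerate}
\end{prop}
In the next two subsections $\bar v<1$ is given, $c_0=(1-\bar v)/2$, and constants may depend on $\bar v$.

\subsection{Complex momenta at one scale}
\begin{lem}\label{one}
Let $\lambda$ be small. Suppose that $H_\lambda(p)$ has gap $c_0\lambda$ and that \eqref{semi} holds with $u_0=\nabla E_\lambda(p)$. Let $K=H_\lambda(p)-E_\lambda(p)$, and let $Q$ be the projection onto $\Psi_\lambda(p)$. If $\delta>0$ is small, then on the complex ball
\[
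|\zeta|\le\rho:=\delta^2(\lambda/b)^{1/2}
\]
the function $E_\lambda(p+\zeta)$ is analytic and $\nabla^2E_\lambda(p+\zeta)=O(b)$. Moreover there is an analytic family $U(\zeta)$ with the following properties.
\begin{enumerate}
\item[\rm(1)] $U(0)=1$ and $\norm{\partial_\mu U(0)}=\norm{\partial_\mu\Psi_\lambda(p)}$. The operators $U^{\pm1}$ and their adjoints are uniformly bounded in the norms $\norm\cdot$ and $\norm{(K+1)^{1/2}\cdot}$.
\item[\rm(2)] $K^\zeta=U^{-1}(H_\lambda(p+\zeta)-E_\lambda(p+\zeta))U$ satisfies
\[
|\ip\varphi{(K^\zeta-K)\psi}|\lesssim\delta^2\norm{K^{1/2}\varphi}\norm{K^{1/2}\psi}.
\]
\item[\rm(3)] $v^\zeta=U^{-1}(v(\zeta)-\nabla E_\lambda(p+\zeta))U$ satisfies $Qv^\zeta Q=0$ and
\[
\norm{(K+\lambda)^{-1/2}v^\zeta(K+\lambda)^{-1/2}}\lesssim(b/\lambda)^{1/2}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Write $H_\lambda(p+\zeta)-E_\lambda(p)-\zeta\cdot u_0=K+B(\zeta)$. By Lemmas \ref{shift} and \ref{sc},
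\begin{equation}\label{relB}
\norm{(K+\lambda)^{-1/2}B(\zeta)(K+\lambda)^{-1/2}}\lesssim|\zeta|(b/\lambda)^{1/2}\qquad\big(|\zeta|\le(\lambda/b)^{1/2}\big).
\end{equation}
For $|\zeta|\le c(\lambda/b)^{1/2}$ with a small $c$, the Neumann series for the resolvent converges on the circle $|z|=c_0\lambda/2$. So $K+B(\zeta)$ has one simple eigenvalue inside this circle. By the Schwarz lemma it is $O(\delta^2\lambda)$ for $|\zeta|\le\rho$, and Cauchy's estimate bounds its Hessian by $O(b)$.

For $|\zeta|\le\rho$ the Riesz projection $Q(\zeta)$ satisfies
\[
\norm{(K+\lambda)^{1/2}(Q(\zeta)-Q)(K+\lambda)^{1/2}}\lesssim\delta^2\lambda .
\]
Put $U=1+(Q(\zeta)-Q)(2Q-1)$. Then $UQ=Q(\zeta)U$, and $U=1+O(\delta^2)$ in each of the norms $\norm{(K+\lambda)^\sigma\cdot}$, $\sigma=0,\pm\frac12$. This gives (1).

By \eqref{relB}, $K^\zeta-K$ is $O(\delta^2)$ relative to $K+\lambda$. It commutes with $Q$ and vanishes on the range of $Q$, while $K+\lambda\lesssim K$ on the complement. This gives (2). The identity in (3) is the Hellmann-Feynman formula. The bound in (3) follows from Lemma \ref{sc}, since $v(\zeta)-\nabla E_\lambda(p+\zeta)=v-u_0+O(b|\zeta|)$.
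\end{proof}

\subsection{Passage to a lower scale}
\begin{lem}\label{step}
There are $\delta>0$ and $\eta_0>0$ with the following property. Let $0<\kappa\le\lambda/2$, $b\ge1$ and $b\lambda^2/\kappa\le\eta_0$. Let $|u|\le\bar v$ and $p=P-(\lambda-\kappa)\varpi(u)$. Suppose that the assumptions of Lemma \ref{one} hold at $p$, that $|\nabla E_\lambda(p)-u|\le(b\lambda)^{1/2}$, and that
\begin{equation}\label{lip}
E_\lambda(p+\eta)\ge E_\lambda(p)-\bar v|\eta|\qquad(\eta\in\RR^3).
\end{equation}
Then $H_\kappa(P)$ has gap $c_0\kappa$. The energy $E_\kappa(P+\zeta)$, the ground state projection and $\kappa R_\kappa^\perp(P+\zeta)$ are analytic and uniformly bounded for $|\zeta|\le\rho=\delta^2(\lambda/b)^{1/2}$. Moreover
\begin{gather}
E_\kappa(P+\zeta)=E_\lambda(p+\zeta)+c+O(b\lambda^2),\label{Estep}\\
\norm{\partial_\mu\Psi_\kappa(P)}\le\norm{\partial_\mu\Psi_\lambda(p)}+Cb(\lambda/\kappa)^{1/2},\label{Pstep}
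\end{gather}
where $c$ does not depend on $\zeta$, and $c=0$ if $u=0$.
\end{lem}
The point is that $\rho$ is determined by $\lambda$ and not by $\kappa$.
\begin{proof}
\emph{Step 1: the reference operator.} Apply \eqref{weyl} with $\alpha=\alpha_u$ restricted to the soft momenta. Then $g$ is regular and $\omega\alpha=u\cdot g$. Put $c=\ip\alpha{\omega\alpha}$ and
\[
\tilde H(\zeta)=W(\alpha)^*H_\kappa(P+\zeta)W(\alpha)-E_\lambda(p+\zeta)-c .
\]
Let $H_u=\Hs-u\cdot\Ps\ge(1-\bar v)\Hs$. Lemma \ref{soft} gives two expressions:
\begin{align}
\tilde H(\zeta)&=H_\lambda(p+\zeta)-E_\lambda(p+\zeta)+H_u-(v(\zeta)-u)\cdot\Xi+\cR(\zeta),\label{low}\\
\tilde H(\zeta)&=\hat H(\zeta)+\big(Y_1+u\cdot\phi(g)\big)+Y_2,\label{high}
\end{align}
where $\hat H(\zeta)=H_\lambda(p+\zeta-\Ps)-E_\lambda(p+\zeta)+\Hs$. This operator commutes with $\Hs$, and $\hat H(0)\ge(1-\bar v)\Hs$ by \eqref{lip}.

Let $\eta_1=b\lambda^2/\kappa$, so that $b\lambda\le\eta_1$. Put
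\[
h=\delta(\lambda/b)^{1/2},\qquad L=1(\Hs\le h),\qquad L^\perp=1-L .
\]
We have $h\ge2\lambda$ if $\eta_0$ is small in terms of $\delta$. With the notation of Lemma \ref{one}, define
\[
H^0=(K+H_u)L+\hat H(0)L^\perp,\qquad\Lambda=H^0+\kappa,\qquad S(\zeta)=U(\zeta)L+L^\perp .
\]
The operator $H^0$ has the ground state $\Psi^0=\Psi_\lambda(p)\otimes\Omega$, with energy $0$ and gap $2c_0\kappa$. We claim that $Z=S^{-1}\tilde HS-H^0$ satisfies
\begin{equation}\label{Z}
\norm{\Lambda^{-1/2}Z\Lambda^{-1/2}}\lesssim\delta+\delta^{-1/2}\eta_1^{1/4}.
\end{equation}

\emph{Step 2: the block $LZL$.} The operator $U$ commutes with $\Xi$ and $H_u$. So by \eqref{low} this block is the compression of
\begin{equation}\label{LL}
(K^\zeta-K)-(\nabla E_\lambda(p+\zeta)-u)\cdot\Xi-v^\zeta\cdot\Xi+U^{-1}\cR U .
\end{equation}
We use the bounds
\begin{gather*}
\norm{\Xi L}\lesssim h,\qquad\norm{\Xi L(\Hs+\kappa)^{-1/2}}^2\lesssim h+\lambda^2/\kappa,\\
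\norm{(\Hs+\kappa)^{-1/2}\Xi(\Hs+\kappa)^{-1/2}}\lesssim(\lambda/\kappa)^{1/2}.
\end{gather*}
Relative to $\Lambda$, the first term of \eqref{LL} is $O(\delta^2)$. The second is $O(\eta_1^{1/2})$, because $\nabla E_\lambda(p+\zeta)-u=O((b\lambda)^{1/2})$. The fourth is $O(h+\lambda^2/\kappa)=O(\eta_1^{1/2})$.

For the third term let $Q^\perp=1-Q$. Lemma \ref{one} (3) and the gap give
\begin{equation}\label{vz}
\begin{gathered}
\norm{K^{-1/2}Q^\perp v^\zeta Q^\perp K^{-1/2}}\lesssim(b/\lambda)^{1/2},\\
\norm{K^{-1/2}Q^\perp v^\zeta Q}+\norm{Qv^\zeta Q^\perp K^{-1/2}}\lesssim b^{1/2}.
\end{gathered}
\end{equation}
So its $Q^\perp Q^\perp$ part is $O((b/\lambda)^{1/2}h)=O(\delta)$. Its off-diagonal parts are $O((bh+\eta_1)^{1/2})=O(\eta_1^{1/4})$, and its $QQ$ part vanishes.

\emph{Step 3: the other blocks.} Here we use \eqref{high}. The difference $\hat H(\zeta)-\hat H(0)=O(\rho)$ occurs only in $L^\perp ZL^\perp$, where it is $O(\rho/h)=O(\delta)$ relative to $\Lambda$.

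The operator $Y_1+u\cdot\phi(g)$ changes $\Hs$ by at most $\lambda$. In these blocks it therefore involves only vectors with $\Hs\ge h/2$. On such vectors $\Hs+\lambda\lesssim\Lambda$ and $T'\lesssim\Lambda+1\lesssim h^{-1}\Lambda$. By Lemma \ref{soft} (2) and Lemma \ref{one} (1), its relative size is $O((\lambda/h)^{1/2})=O(\delta^{-1/2}\eta_1^{1/4})$.

Finally $Y_2$ is $O(\lambda^2/\kappa)$ relative to $\Lambda$. This proves \eqref{Z}.

\emph{Step 4: the eigenvalue.} Choose first $\delta$ and then $\eta_0$ so that \eqref{Z} is small. At $\zeta=0$ we have $S=1$, and the min-max principle gives the gap $c_0\kappa$. For $|\zeta|\le\rho$ the Neumann series gives $(H^0+Z-z)^{-1}=O(\kappa^{-1})$ on the circle $|z|=c_0\kappa$. Inside the circle there is one simple eigenvalue $z(\zeta)$, with $|z(\zeta)|\le c_0\kappa/2$. Since $S^{\pm1}$ are uniformly bounded, the claims on analyticity and boundedness follow by contour integration.

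Write the eigenvector as $\Psi^0+\chi(\zeta)$ with $\chi\perp\Psi^0$, and let $Q_0^\perp$ project onto the complement of $\Psi^0$. The eigenvalue equation gives
\[
\norm{\Lambda^{1/2}\chi}\lesssim\norm{\Lambda^{-1/2}Q_0^\perp Z\Psi^0},\qquad z(\zeta)=\ip{\Psi^0}{Z\Psi^0}+\ip{Z^*\Psi^0}\chi .
\]
We estimate $\Lambda^{-1/2}Z\Psi^0$ term by term. The first term of \eqref{LL} annihilates $\Psi^0$. The second contributes $O((b\lambda)^{1/2}\norm{\omega^{-1/2}g})$, the third $O(b^{1/2}\norm g)$ by \eqref{vz}, and the fourth $O(\lambda)$. The block $L^\perp ZL$ contributes only through $Y_2$, which gives $O(\lambda^{3/2})$. The sum is $O(b^{1/2}\lambda)$, and the same holds for $Z^*$. Also $\ip{\Psi^0}{Z\Psi^0}=O(\lambda^2)$, since $\ip\Omega{\Xi\Omega}=0$. Hence
\[
z(\zeta)=O(b\lambda^2),\qquad\chi(\zeta)=O(b^{1/2}\lambda\kappa^{-1/2}),
\]
which proves \eqref{Estep}.

The vector $W(\alpha)S(\zeta)(\Psi^0+\chi(\zeta))$ is an eigenvector of $H_\kappa(P+\zeta)$, of norm at least $1$ at $\zeta=0$. By Cauchy's estimate $\partial_\mu\chi(0)=O(b(\lambda/\kappa)^{1/2})$, where $\delta$ is now a fixed constant. Together with Lemma \ref{one} (1), this gives \eqref{Pstep}.
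\end{proof}

\subsection{The initial scale}
For numbers $r>0$, $\lambda_0>0$, $\bar v<1$ and $C_0\ge1$ we consider two conditions on the ball $|p|\le2r$.
\begin{enumerate}
\item[\bf(S1)] $E_\lambda(p+\eta)\ge E_\lambda(p)-\min(\bar v,C_0r)|\eta|$ for all $\lambda\le\lambda_0$ and $\eta\in\RR^3$.
\item[\bf(S2)] $H_{\lambda_0}(p)$ has gap $c_0\lambda_0$, and $\norm{\nabla^2E_{\lambda_0}(p)}\le C_0$.
\end{enumerate}
\begin{lem}\label{start}
\begin{enumerate}
\item[\rm(1)] For every $r\ge1$ there are $\bar v$ and $C_0$ such that, for each $\lambda_0>0$, (S1) and (S2) hold when $|e|$ is sufficiently small.
\item[\rm(2)] For every $e$ there are $C_0$ and $c>0$ such that (S1) and (S2) hold with $\bar v=1/2$ and $r=c\lambda_0^{1/2}$, for all small $\lambda_0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\omega_M(P)=\sqrt{P^2+M^2}$. At $e=0$ we have $E_\lambda=\omega_M$, and by convexity $H_\lambda(p)$ has gap $(1-|\nabla\omega_M(p)|)\lambda$. Apply Lemma \ref{soft} (2), regarding all interacting photons as soft, so that $\nu=O(e)$. It shows that the interaction is form bounded by $O(e)(H_\lambda(P)|_{e=0}+1)$, uniformly in $\lambda$, $P$ and a complex shift $\zeta$. Hence $E_\lambda=(1+O(e))\omega_M$.

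Since $E_\lambda-C|P|^2$ is concave, it follows that $\nabla E_\lambda=\nabla\omega_M+O(|e|^{1/2})$ almost everywhere on $|P|\le2r+1$. Choose $\bar v<1$ larger than the maximum of $|\nabla\omega_M|$ on this ball, and let $C_0=1+1/M$. Then (S1) holds for small $e$ when $|p+\eta|\le2r+1$. Outside this ball $E_\lambda(p+\eta)\ge E_\lambda(p)$. At fixed $\lambda_0$, condition (S2) follows from analytic perturbation theory, which also shows that $\nabla^2E_{\lambda_0}\to\nabla^2\omega_M$ as $e\to0$.

(2) By Lemma \ref{PF}, evenness and concavity, $0\le E_\lambda(P)-E_\lambda(0)\le C|P|^2$. Using concavity again, $E_\lambda$ has Lipschitz constant $O(r)$ on $|P|\le4r$. This gives (S1) for $|\eta|\le2r$. For larger $\eta$ we use $E_\lambda(p+\eta)\ge E_\lambda(0)\ge E_\lambda(p)-4Cr^2$.

By Proposition \ref{gap}, Lemma \ref{one} applies at $p=0$ with $b=1$. It bounds the Hessian on a ball of radius proportional to $\lambda_0^{1/2}$. By \eqref{relB} the gap stays above $\lambda_0/4$ on such a ball.
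\end{proof}

\subsection{Proof of Proposition \ref{shell}}
\begin{proof}[Proof of Proposition \ref{shell}]
By Lemma \ref{start} we may assume (S1) and (S2), with $\lambda_0$ and $\lambda_0/r$ as small as we wish in terms of $\bar v$ and $C_0$. For small $e$ the radius $r$ can be taken arbitrarily large. We put $P_*=r/2$ and abbreviate $E_n=E_{\lambda_n}$, $\Psi_n=\Psi_{\lambda_n}$.

Let $r_n=r(1+\frac1{n+1})$, $d_n=r_n-r_{n+1}$ and $b_n=4C_0(n+2)^2$. We show by induction that, on $|P|\le r_n$, the operator $H_{\lambda_n}(P)$ has gap $c_0\lambda_n$ and $\norm{\nabla^2E_n}\le2C_0$. For $n=0$ this is (S2).

Let $|P|\le r_{n+1}$ and $0<\kappa\le\lambda_n/2$. Put $u=\nabla E_n(P)$ and $p=P-(\lambda_n-\kappa)\varpi(u)$. By (S1) we have $|u|\le\bar v$, so $|p-P|\le C\lambda_n\le d_n/2$. Consequently $|\nabla E_n(p)-u|\le(b_n\lambda_n)^{1/2}$. Inequality \eqref{semi} holds at $p$ with $b=b_n$. Indeed, for $|\eta|\le d_n/2$ it follows from the Hessian bound, and for larger $\eta$ it follows from (S1), since $2C_0r|\eta|\le b_n|\eta|^2$. Thus
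\begin{equation}\label{applies}
\text{Lemma \ref{step} applies with $\lambda=\lambda_n$ and $b=b_n$ whenever }b_n\lambda_n^2/\kappa\le\eta_0 .
\end{equation}
Take $\kappa=\lambda_{n+1}$. We obtain the gap, and Cauchy's estimate applied to \eqref{Estep} gives
\begin{equation}\label{incr}
\nabla^jE_{n+1}(P)=\nabla^jE_n(p)+O\big(b_n^{1+j/2}\lambda_n^{2-j/2}\big),\qquad j=1,2,3 .
\end{equation}
For $j=2$ the sum of these errors is $O(\lambda_0)$, which closes the induction. For $j=3$ the errors are summable. This proves (1).

By (1) and \eqref{incr}, $\nabla^2E_{n+1}-\nabla^2E_n=\tO(\lambda_n)$ and
\[
\nabla E_{n+1}-\nabla E_n=-(\lambda_n-\lambda_{n+1})\nabla^2E_n\,\varpi(\nabla E_n)+\tO(\lambda_n^{3/2}).
\]
Since $E_n\to E$, summation proves (2). Summing \eqref{Pstep} gives
\begin{equation}\label{dPsi}
\nabla\Psi_\kappa=\tO(1).
\end{equation}

At $P=0$ we have $u=0$, and Lemma \ref{soft} (1) gives
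\[
H_{\lambda_{n+1}}(0)-E_n(0)=K+\Hs-v\cdot\Xi+\cR(0).
\]
As $K\nabla\Psi_n=-v\Psi_n$, this operator maps $\Psi_n\otimes\Omega-\sum_\mu\partial_\mu\Psi_n\otimes\Xi_\mu\Omega$ to a vector of norm $\tO(\lambda_n^2)$. Also $E_{n+1}(0)-E_n(0)=\tO(\lambda_n^2)$ by \eqref{Estep}. The gap then yields $\Psi_{n+1}(0)-\Psi_n(0)\otimes\Omega=\tO(\lambda_n)$, for a suitable choice of signs. So the vectors $\Psi_n(0)\otimes\Omega$ converge. By \eqref{cont} the limit is a ground state of $H(0)$. This proves (3).

For (4) let $\kappa$ be small, and choose $m$ with $\kappa^{5/9}\le\lambda_m<2\kappa^{5/9}$. Then $b_m\lambda_m^2/\kappa=\tO(\kappa^{1/9})$, so \eqref{applies} holds with $n=m$. Hence $E_\kappa$, the ground state projection and $\kappa R_\kappa^\perp$ are bounded and analytic on complex balls of radius $\rho$, where $\rho^{-1}=\tO(\kappa^{-5/18})$. The same holds for $\Psi_\kappa$ on balls of comparable radius. Their derivatives of order $j$ are therefore $O(\rho^{-j})$. Since $5/18<2/7$, this proves the claim for $R_\kappa^\perp$.

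Finally let $f$ be $\nabla\Psi_\kappa$ or $\nabla^2E_\kappa$. On the real ball $|P|\le r$ we have $f=\tO(1)$, by \eqref{dPsi} and (1), and $\nabla^lf=O(\rho^{-l-2})$ for every $l$. The Landau-Kolmogorov interpolation inequality gives $\nabla^jf=\tO(\rho^{-j(1+2/l)})$ for $j\le l$. For large $l$ this is $\tO(\tau^{-j})$.
\end{proof}

\section{Soft and hard photons under the external force}\label{s6}
We now assume (A2). Let $\kappa$ be the member of the sequence $\lambda_n$ with
\[
\ep^{10/13}\le\kappa<2\ep^{10/13},
\]
and let $\tau=\kappa^{2/7}$. Then $\ep/(\kappa\tau)=O(\ep^{1/91})$. From here on the soft photons are those with $|k|<\kappa$.

\subsection{The classical soft field}
Put $u_\kappa(s)=\nabla E_\kappa(P(s))$. For $|k|<\kappa$ let $\alpha(s,k)$ solve
\begin{equation}\label{alpha}
i\ep\partial_s\alpha=(\omega-k\cdot u_\kappa)\alpha-e\,u_\kappa\cdot G,\qquad\alpha(0)=0 .
\end{equation}
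Since $|\alpha|\lesssim\ep^{-1}\omega^{-1/2}$, this is a one-photon vector. We define
\[
p(s)=P(s)-\Pi[\alpha(s)],\qquad I(s)=\int_0^s\Frad\,ds' .
\]
Differentiation of the right-hand side and comparison with \eqref{Frad} show that
\begin{equation}\label{schott}
I=\frac{e^2}{6\pi}\big(\gamma^2\dot u+\gamma^4(u\cdot\dot u)u\big)-\Prad .
\end{equation}
\begin{lem}\label{classical}
We have $|\alpha|\lesssim\omega^{-3/2}$ and, for $j\ge1$,
\[
\partial_s^j\alpha=\tO(\tau^{-j})\,\omega^{-3/2},\qquad\partial_s^jp=\tO(\tau^{1-j}).
\]
Moreover
\begin{equation}\label{pexp}
p=P-\kappa\varpi(u_\kappa)+\ep I+\tO(\ep^2/\kappa).
\end{equation}
\end{lem}
\begin{proof}
By Proposition \ref{shell}, $u_\kappa-u=\tO(\kappa)$ in $C^1$. So in \eqref{schott} we may replace $u$ by $u_\kappa$, and in this proof we write $u$ for $u_\kappa$. This function vanishes near $s=0$, is bounded in $C^2$, and satisfies $\partial^j_su=\tO(\tau^{1-j})$ for $j\ge1$. Let $d(s)=1-\hat k\cdot u(s)$. With $\alpha_u$ and $\Theta$ from \eqref{alphau}, we have $\alpha=\alpha_{u(s)}+\beta$, where
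\begin{equation}\label{beta}
\beta(s,k)=-\omega^{-3/2}\int_0^s\exp\Big(-\frac{i\omega}\ep\int_{s'}^sd\Big)\dot\Theta(s')\,ds' .
\end{equation}
This gives the bound on $\alpha$.

The derivative $\alpha_j=\partial_s^j\alpha$ solves $i\ep\partial_s\alpha_j=\omega d\,\alpha_j+\omega d\,\sigma_j$ with zero initial value, where
\[
\sigma_j=-\frac1{\omega d}\Big(\sum_{l=1}^j\binom jl(k\cdot\partial_s^lu)\alpha_{j-l}+e\,\partial_s^ju\cdot G\Big).
\]
Applying Duhamel's formula to $\alpha_j+\sigma_j$, we get $|\alpha_j|\le|\sigma_j|+\int_0^s|\dot\sigma_j|$. By induction on $j$,
\[
|\sigma_j|+|\dot\sigma_j|\le C|\alpha_j|+\tO(\tau^{-j})\,\omega^{-3/2},
\]
where the term $|\alpha_j|$ occurs only in $\dot\sigma_j$. Gronwall's inequality bounds $\alpha_j$ as claimed. It follows that $\partial_s^j\Pi[\alpha]=\tO(\kappa\tau^{-j})$, and the bound on $\partial_s^jp$ follows since $\kappa\le\tau$.

Next, $eG+k\alpha_u=\omega^{-1/2}d\,\nabla_u\Theta$, and
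\[
\Pi[\alpha]=\kappa\varpi(u)+2{\rm Re}\ip{eG+k\alpha_u}\beta+\ip\beta{k\beta}.
\]
Fix $s$ and $\hat k$, and use $y=\int_{s'}^sd$ as the variable in \eqref{beta}. Put $\mathsf f(y)=\dot\Theta(s')/d(s')$, extended by zero for large $y$. This real function is Lipschitz on $[0,\infty)$ with compact support, uniformly in the parameters. We have $\beta=-\omega^{-3/2}\hat{\mathsf f}(\omega/\ep)$, where $\hat{\mathsf f}(z)=\int_0^\infty e^{-izy}\mathsf f(y)dy=O(1/(1+|z|))$. Plancherel's formula and Dirichlet's integral give
\[
\int_0^X|\hat{\mathsf f}|^2dz=\pi\int_0^s\frac{|\dot\Theta|^2}d\,ds'+O\Big(\frac1X\Big),\qquad
\int_0^X{\rm Re}\,\hat{\mathsf f}\,dz=\frac\pi2\frac{\dot\Theta(s)}{d(s)}+O\Big(\frac{\log X}X\Big).
\]
Taking $X=\kappa/\ep$, we obtain
\begin{equation}\label{Pi}
\Pi[\alpha]=\kappa\varpi(u)+\ep\pi\int_0^sds'\!\int_{S^2}\frac{\hat k\,|\dot\Theta|^2}d\,d\hat k-\ep\pi\int_{S^2}\nabla_u\Theta\cdot\dot\Theta\,d\hat k+\tO(\ep^2/\kappa).
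\end{equation}

It remains to compute the angular integrals. From \eqref{alphau},
\[
\frac{16\pi^3}{e^2}|\dot\Theta|^2=\frac{\dot u^2}{d^2}+\frac{2(u\cdot\dot u)(\hat k\cdot\dot u)}{d^3}-\frac{(\hat k\cdot\dot u)^2}{\gamma^2d^4}.
\]
Differentiating $\int d^{-2}d\hat k=4\pi\gamma^2$ with respect to $u$ gives
\begin{gather*}
\int\frac{\hat k_i}{d^3}d\hat k=4\pi\gamma^4u_i,\qquad
\int\frac{\hat k_i\hat k_j}{d^4}d\hat k=\frac{4\pi}3(\gamma^4\delta_{ij}+4\gamma^6u_iu_j),\\
\int\frac{\hat k_i\hat k_j\hat k_l}{d^5}d\hat k=\frac{4\pi}3\gamma^6(\delta_{ij}u_l+\delta_{il}u_j+\delta_{jl}u_i)+8\pi\gamma^8u_iu_ju_l .
\end{gather*}
Therefore
\[
\pi\int|\dot\Theta|^2d\hat k=\frac{e^2}{6\pi}\big(\gamma^2\dot u^2+\gamma^4(u\cdot\dot u)^2\big),\qquad
\pi\int\frac{\hat k\,|\dot\Theta|^2}d\,d\hat k=\mathcal Wu .
\]
Polarizing the first identity in $\dot u$ evaluates the last integral in \eqref{Pi}. By \eqref{schott}, the terms of order $\ep$ in \eqref{Pi} add up to $-\ep I$.
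\end{proof}

\subsection{Adiabatic solution for the hard photons}
We consider functions of $s\in[0,s_*]$ and of a real vector $\xi$ with $|\xi|\le\kappa$. We write $f\in\cS(y)$ if $\partial_s^j\partial_\xi^\beta f=\tO(y\,\tau^{-j-|\beta|})$ for all $j$ and $\beta$. Let $H_\kappa$, $E_\kappa$, $\Psi=\Psi_\kappa$ and $R^\perp=R^\perp_\kappa$ be evaluated at $p(s)+\xi$. By Proposition \ref{shell} (4) and Lemma \ref{classical},
\[
\Psi,\ \partial_s\Psi,\ \nabla_\xi\Psi\in\cS(1),\qquad R^\perp\in\cS(\kappa^{-1}).
\]
\begin{lem}\label{adiab}
There are unit vectors $\Psi^\ep(s,\xi)\in\Dom(H_\kappa)$ and a real function $\theta(s,\xi)$ such that
\begin{gather*}
(i\ep\partial_s-H_\kappa+\theta)\Psi^\ep\in\cS(\ep^{10}),\\
\Psi^\ep-\Psi\in\cS(\ep/\kappa),\qquad\theta-E_\kappa\in\cS(\ep^2/\kappa).
\end{gather*}
\end{lem}
\begin{proof}
Put $\chi_0=\Psi$ and, for $n\ge1$,
\[
\theta_n=-\ip\Psi{\partial_s\chi_{n-1}},\qquad
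\chi_n=R^\perp\Big(\partial_s\chi_{n-1}+\sum_{j=1}^{n-1}\theta_j\chi_{n-j}\Big).
\]
Then $(H_\kappa-E_\kappa)\chi_n=\partial_s\chi_{n-1}+\sum_{j=1}^n\theta_j\chi_{n-j}$. Since $\Psi$ is real, $\theta_1=0$. For $n\ge2$ we have $\theta_n=\ip{\partial_s\Psi}{\chi_{n-1}}$, because $\chi_{n-1}\perp\Psi$. By induction,
\[
\chi_n\in\cS\big(\kappa^{-1}(\kappa\tau)^{1-n}\big),\qquad\theta_{n+1}\in\cS\big(\kappa^{-1}(\kappa\tau)^{1-n}\big),\qquad n\ge1 .
\]
Let $\tilde\Psi=\sum_{n=0}^l(i\ep)^n\chi_n$ and $\tilde\theta=E_\kappa+\sum_{n=2}^l(i\ep)^n\theta_n$. Then
\[
(i\ep\partial_s-H_\kappa+\tilde\theta)\tilde\Psi\in\cS\big(\ep(\ep/\kappa\tau)^l\big),
\]
which is contained in $\cS(\ep^{10})$ for a large fixed $l$. This equation implies that $\ep\partial_s\norm{\tilde\Psi}+({\rm Im}\,\tilde\theta)\norm{\tilde\Psi}\in\cS(\ep^{10})$. So we can take $\Psi^\ep=\tilde\Psi/\norm{\tilde\Psi}$ and $\theta={\rm Re}\,\tilde\theta$.
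\end{proof}
Put $X=\nabla_\xi\Psi^\ep$ and $w=\nabla_\xi\theta$. Differentiating the relations of Lemma \ref{adiab} in $\xi$ gives
\begin{gather}
(i\ep\partial_s-H_\kappa+\theta)X=(v-w)\Psi^\ep+O(\ep^9),\label{X}\\
X=\tO(1),\qquad\ip{\Psi^\ep}X=\tO(\ep/\kappa\tau),\qquad w=\nabla E_\kappa(p+\xi)+\tO(\ep^2/\kappa\tau).\label{w}
\end{gather}
In the second bound of \eqref{w} we used $\ip\Psi{\nabla\Psi}=0$.

\section{Proof of the main theorem}\label{s7}
Fix $|\xi|\le\kappa$, and let $\psi(s)=\psi(s,\xi)$ solve \eqref{SE}. We first remove the classical field. We have
\[
W(\alpha)^*\,i\ep\partial_sW(\alpha)=\phi(i\ep\partial_s\alpha)+\text{a real number},
\]
and \eqref{alpha} says that $\omega\alpha-i\ep\partial_s\alpha=u_\kappa\cdot g$. The function $g$ is regular by Lemma \ref{classical}. We use \eqref{weyl} and Lemma \ref{soft} (1), with the cutoffs $(0,\kappa)$ in place of $(\kappa,\lambda)$. They show that, after multiplication by a suitable phase, $\tilde\psi(s)=W(\alpha(s))^*\psi(s)$ solves $\cL\tilde\psi=0$, where
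\begin{gather*}
\cL=i\ep\partial_s-\tilde H+\theta,\\
\tilde H=H_\kappa+(\Hs-u_\kappa\cdot\Ps)-(v-u_\kappa)\cdot\Xi+\cR(0).
\end{gather*}
Our approximate solution is
\[
\Phi=\Phi_0+\Phi_1,\qquad\Phi_0=\Psi^\ep\otimes\Omega,\qquad\Phi_1=-\sum_\mu X_\mu\otimes\Xi_\mu\Omega=\tO(\kappa).
\]
It lies in the domain of $\tilde H$ by Lemma \ref{soft} (1).
\begin{lem}\label{approx}
We have $\cL\Phi=\tO(\kappa^2)$, and $\chi:=\tilde\psi-\Phi=\tO(\kappa^2/\ep)$.
\end{lem}
\begin{proof}
Lemmas \ref{adiab} and \ref{soft} (1) give
\[
\cL\Phi_0=(v-u_\kappa)\cdot\Xi\,\Phi_0+O(\kappa^2).
\]
On vectors with one soft photon, $\tilde H-H_\kappa=O(\kappa)$. Moreover $\ep\partial_s\Xi\Omega=\tO(\ep\kappa/\tau)=\tO(\kappa^2)$ by Lemma \ref{classical}. So \eqref{X} gives
\[
\cL\Phi_1=-(v-w)\cdot\Xi\,\Phi_0+\tO(\kappa^2).
\]
By \eqref{w} and \eqref{pexp}, $w-u_\kappa=\tO(\kappa)$. Adding the two formulas proves the first claim.

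All the $\chi_n$ with $n\ge1$ in the proof of Lemma \ref{adiab} vanish near $s=0$. Hence $\Phi(0)=\Psi_\kappa(\xi)\otimes\Omega+\tO(\kappa)$. By Proposition \ref{shell} (3) and \eqref{dPsi}, this equals $\Psi_{\rm g}+\tO(\kappa)$. Duhamel's formula gives the second claim.
\end{proof}
Let $V(s,\xi)=\ip{\psi(s)}{\nabla H(\xi+P(s))\psi(s)}$ be the mean velocity in the fiber.
\begin{lem}\label{vel}
Uniformly in $s$ and $|\xi|\le\kappa$, we have $\int_0^s(V-w)\,ds'=\tO(\ep^{92/91})$.
\end{lem}
\begin{proof}
We have $V=\ip{\tilde\psi}{\tilde v\tilde\psi}$, where $\tilde v$ is the gradient of $T(D_\kappa(p+\xi)+\zeta-\Xi)$ at $\zeta=0$. This operator is uniformly bounded. Differentiate the identity of Lemma \ref{soft} (1) in $\zeta$, using Cauchy's estimate for $\cR$. It follows that $\tilde v-v=O(\kappa)$ on vectors with at most one soft photon, and that $\ip{\Phi_0}{(\tilde v-v)\Phi_0}=O(\kappa^2)$. Also $\ip{\Phi_1}{(v-w)\Phi_0}=0$. Substituting $\tilde\psi=\Phi+\chi$, we find
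\begin{equation}\label{Vw}
V-w=\ip{\Psi^\ep}{(v-w)\Psi^\ep}+2{\rm Re}\ip\chi{(v-w)\Phi_0}+\tO\big(\kappa^2+\norm\chi^2\big).
\end{equation}
By \eqref{X} and Lemma \ref{adiab}, the first term equals $i\ep\partial_s\ip{\Psi^\ep}X+O(\ep^9)$. By \eqref{w}, its integral is $\tO(\ep^2/\kappa\tau)=\tO(\ep^{92/91})$.

For the second term, \eqref{X} gives $\cL(X\otimes\Omega)=(v-w)\Phi_0+\tO(\kappa)$, while $\cL\chi=\tO(\kappa^2)$. Since $\tilde H-\theta$ is self-adjoint,
\begin{align*}
i\ep\partial_s\ip\chi{X\otimes\Omega}&=\ip\chi{\cL(X\otimes\Omega)}-\ip{\cL\chi}{X\otimes\Omega}\\
&=\ip\chi{(v-w)\Phi_0}+\tO(\kappa\norm\chi+\kappa^2).
\end{align*}
Lemma \ref{approx} gives $\chi=\tO(\ep^{7/13})$. So the integral of the second term of \eqref{Vw} is $\tO(\ep^{17/13})$, and the remainder in \eqref{Vw} is $\tO(\ep^{14/13})$. Both are smaller than $\ep^{92/91}$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{main}]
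Insert \eqref{pexp} into \eqref{w} and expand around $P(s)$, using Proposition \ref{shell} (1). This gives
\[
w=\nabla E_\kappa(P)+\nabla^2E_\kappa(P)\big(\xi-\kappa\varpi(u_\kappa)+\ep I\big)+\tO(\ep^{92/91}).
\]
By Proposition \ref{shell} (2), the term containing $\varpi$ turns $\nabla E_\kappa$ into $\nabla E$, with an error $\tO(\kappa^{3/2})=\tO(\ep^{15/13})$. Hence
\begin{equation}\label{wfin}
w=u+\nabla^2E(P)(\xi+\ep I)+\tO(\ep^{92/91}).
\end{equation}
The support of $f_\ep$ lies in $\{|\xi|\le\kappa\}$, and $\langle x\rangle_0=0$ because $f_\ep$ is real. Since $x=i\nabla_\xi$, equation \eqref{SE} gives
\[
\ep\langle x\rangle_s=\int|f_\ep(\xi)|^2\int_0^sV(s',\xi)\,ds'\,d\xi .
\]
We apply Lemma \ref{vel} and \eqref{wfin}. The term linear in $\xi$ drops out, as $f_\ep$ is even. Thus
\[
\ep\langle x\rangle_s=\int_0^s\big(u+\ep\nabla^2E(P)I\big)ds'+\tO(\ep^{92/91}).
\]
Since $\mathsf p_\ep=P+\ep I$, the integral equals $\mathsf q_\ep(s)+O(\ep^2)$. As $92/91>1.01$, this proves \eqref{main1}.

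For the energy, \eqref{SE} gives $\partial_s\langle H\rangle_s=F\cdot\partial_s\,\ep\langle x\rangle_s$. By Lemma \ref{shift} and evenness, $\langle H\rangle_0=E(0)+O(\ep^{8/5})$. We integrate by parts and use \eqref{main1} and $\nabla^2E(P)F=\dot u$. The result is
\[
\langle H\rangle_s=E(P(s))+\ep\int_0^s\dot u\cdot I\,ds'+O(\ep^{1.01}).
\]
By \eqref{schott}, $\dot u\cdot I=(1-u^2)\mathcal W-\dot u\cdot\Prad=\mathcal W-\partial_s(u\cdot\Prad)$. Since $E(P)-\ep u\cdot\Prad=E(P-\ep\Prad)+O(\ep^2)$, we obtain \eqref{main2}.
\end{proof}
We close with the case of a small charge.
\begin{exa}\label{ex}
Let $F$ be any smooth force on $[0,s_*]$ which vanishes near $0$. Then (A2) holds for all sufficiently small $|e|$, however relativistic the motion is. By \eqref{incr} and the proof of Lemma \ref{start} (1), $\nabla^2E$ converges locally uniformly to $\nabla^2\sqrt{P^2+M^2}$ as $e\to0$. So the Hessian is positive along the trajectory, and the radiated energy $\ep\int\mathcal W$ is strictly positive unless $e=0$ or $F=0$. After the force is switched off, \eqref{schott} shows that $\mathsf q_\ep$ moves with the constant velocity $\nabla E(P-\ep\Prad)$. The particle has then lost exactly the momentum carried away by its radiation.
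\end{exa}

\end{document}
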